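\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\allowdisplaybreaks

\begin{document}

\title[Isoperimetric inequalities for K\"ahler metrics]{Isoperimetric inequalities and continuity of the volume density of K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

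\begin{abstract}
Let $(X,\omega_X)$ be a compact K\"ahler manifold of dimension $n\ge2$, and let $\omega\in[\omega_X]$ be a K\"ahler metric with $\omega^n=e^F\omega_X^n$. A bound on $F$ is known to give a uniform $L^2$-Sobolev inequality for $\omega$, with no assumption on curvature. We determine what is needed for the isoperimetric inequality. If $F$ has a modulus of continuity $m$ with $\int_0^1m(r)^2r^{-1}dr<\infty$, then the isoperimetric inequality holds with the Euclidean exponent and a uniform constant. This square Dini condition is sharp on every $X$. In particular, the Cheeger constant can tend to zero while $F$ tends to zero uniformly. The inequality is proved by means of an auxiliary parabolic Monge-Amp\`ere equation, and the examples are built from Riesz products.
\end{abstract}

\subjclass[2020]{Primary: 32W20; Secondary: 53C55, 46E35.}
\keywords{Complex Monge-Amp\`ere equation; isoperimetric inequality; Sobolev inequality; square Dini condition.}

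\maketitle

\section{Introduction}

In \cite{GPSS1,GPSS2}, Guo-Phong-Song-Sturm showed that much of the analysis on a compact K\"ahler manifold is governed by the volume form alone. Let $(X,\omega_X)$ be a compact connected K\"ahler manifold of dimension $n\geq2$, and let $\omega$ be a smooth K\"ahler metric with
\begin{equation}\label{ma}
\omega=\omega_X+\ddb\varphi,\qquad \omega^n=e^F\omega_X^n,\qquad \sup_X\varphi=0 .
\end{equation}
If $e^F$ is bounded in $L^p$ for some $p>1$, then for every $1<q<\frac n{n-1}$ there is a uniform constant $C$ such that
\begin{equation}\label{l2}
\Big(\int_X|f-\bar f|^{2q}\omega^n\Big)^{\frac1q}\le C\int_X|\D f|_\omega^2\,\omega^n,\qquad f\in C^1(X),
\end{equation}
where $\bar f$ is the mean of $f$. The proof rests on comparison with auxiliary Monge-Amp\`ere equations, a method due to Chen-Cheng \cite{CC} and Guo-Phong-Tong \cite{GPT}; see \cite{GT,V} for extensions. At the critical exponent $q=\frac n{n-1}$, Zhang-Zhang \cite{ZZ} obtained an estimate with a logarithmic correction. Very recently, Guo-Song-Sturm \cite{GSS} showed that \eqref{l2} fails at this exponent, even when $e^F$ is bounded from above.

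These results concern the $L^2$-norm of the gradient. They leave open whether the volume form also controls the \emph{isoperimetric inequality}
\begin{equation}\label{iso}
\Area_\omega(\p E)\ge c\,\min\{\Vol_\omega(E),\Vol_\omega(X\setminus E)\}^{\frac{2n-1}{2n}},
\end{equation}
or at least the \emph{Cheeger constant}
\[
h(\omega)=\inf_E\frac{\Area_\omega(\p E)}{\min\{\Vol_\omega(E),\Vol_\omega(X\setminus E)\}} .
\]
Here $E$ ranges over the nonempty proper open subsets of $X$ with smooth boundary. The classical estimates of these constants use a lower bound on the Ricci curvature \cite{Cr}; see \cite{TZ} for the K\"ahler-Ricci flow. For H\"older continuous densities one can appeal to the $C^{2,\alpha}$ theory of \eqref{ma}, see \cite{LWZ}. In this paper we find the exact amount of continuity of $F$ that is required.

By a \emph{modulus} we mean a continuous nondecreasing function $m$ on $[0,\infty)$ with $m(0)=0$. Let $d$ be the distance of $\omega_X$, and denote by $\cK(m)$ the set of smooth K\"ahler metrics \eqref{ma} with
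\[
|F(x)-F(y)|\le m(d(x,y)),\qquad x,y\in X.
\]
The relevant assumption turns out to be the \emph{square Dini condition}
\begin{equation}\label{sd}
\int_0^1\frac{m(r)^2}{r}\,dr<\infty .
\end{equation}

\begin{theo}[Isoperimetric inequality]\label{main1}
Assume $m$ is a modulus satisfying \eqref{sd}. Then there is $c>0$, depending only on $X$, $\omega_X$ and $m$, such that \eqref{iso} holds for every $\omega\in\cK(m)$ and every open set $E\subset X$ with smooth boundary.
\end{theo}

No smallness of $F$ is assumed. By the standard consequences of the coarea formula \cite{M}, we obtain all the Sobolev inequalities with Euclidean exponents.

\begin{cor}[Sobolev inequalities]
Assume \eqref{sd}, and let $1\le p<2n$. There is $C$, depending only on $X$, $\omega_X$, $m$ and $p$, such that for every $\omega\in\cK(m)$,
\[
\|f-\bar f\|_{L^{\frac{2np}{2n-p}}(X,\omega^n)}\le C\big\||\D f|_\omega\big\|_{L^p(X,\omega^n)},\qquad f\in C^1(X).
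\]
\end{cor}

Under a mild regularity assumption on the modulus, condition \eqref{sd} is also necessary, on every manifold and already for the Cheeger constant.

\begin{theo}[Sharpness]\label{main2}
Assume $m$ is a modulus such that $m(r)/\sqrt r$ is nonincreasing and \eqref{sd} fails. Then $\inf_{\omega\in\cK(m)}h(\omega)=0$.
\end{theo}

For example, if $m(r)$ is comparable to $|\log r|^{-\beta}$ near $0$, then \eqref{iso} holds uniformly on $\cK(m)$ exactly when $\beta>\frac12$. Since $F$ vanishes somewhere, we always have $|F|\le m(\operatorname{diam}X)$. Applying Theorem \ref{main2} to small multiples of one modulus, we see that \eqref{l2} has no $L^1$ analogue under any bound on the size of $F$.

\begin{cor}[Pinched densities]
On every compact K\"ahler manifold $(X,\omega_X)$ of dimension $n\ge2$, there are K\"ahler metrics $\omega_j\in[\omega_X]$ with $\omega_j^n/\omega_X^n\to1$ uniformly and $h(\omega_j)\to0$.
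\end{cor}

\begin{rem}
Theorem \ref{main1} cannot be deduced from a second order estimate for \eqref{ma}. For $\frac12<\beta\le1$ in the example above, the metrics in $\cK(m)$ are bounded neither above nor below by fixed positive multiples of $\omega_X$ (Remark \ref{unbdd}). Condition \eqref{sd} is familiar from the work of Carleson \cite{Car} on quasiconformal maps and of Fabes-Jerison-Kenig \cite{FJK} on elliptic measure. Our examples are in the spirit of the singular measures of \cite{CFK,FJK}.
\end{rem}

The paper is organized as follows. In Section \ref{sec-flow}, we smooth $\omega$ by a parabolic Monge-Amp\`ere equation, as in \cite{SzT}. We bound the evolving metric from below by a downward induction on the symmetric functions of its eigenvalues. In Section \ref{sec-heat}, we show that the square root of the evolving volume density almost solves the conjugate heat equation. The error is quadratic, which is the source of the square in \eqref{sd}. In Section \ref{sec-iso}, we prove Theorem \ref{main1} by adapting the entropy of Perelman and Ni \cite{P,N1} and the heat flow argument of Ledoux \cite{Le}. Theorem \ref{main2} is proved in Section \ref{sec-ex}.

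\section{An auxiliary parabolic Monge-Amp\`ere equation}\label{sec-flow}

In Sections \ref{sec-flow}--\ref{sec-iso} we fix $\omega\in\cK(m)$. Positive constants $C$, $c$ depend only on $X$, $\omega_X$, $m$ and may change from line to line. We have $|F|\le C$, and hence $|\varphi|\le C$ by Yau's zero order estimate \cite{Y}.

Let $\eps\in(0,1)$ be a constant to be chosen. Constants which also depend on $\eps$ are denoted by $C_\eps$. By mollification, there is $G\in C^\infty(X)$ with
\[
|F-G|\le\eps,\qquad \|G\|_{C^2(X,\omega_X)}\le C_\eps .
\]
By Cao's theorem \cite{Ca}, the equation
\begin{equation}\label{flow}
\p_t\varphi_t=\log\frac{\omega_t^n}{\omega_X^n}-G,\qquad \omega_t=\omega_X+\ddb\varphi_t>0,\qquad\varphi_0=\varphi,
\end{equation}
has a smooth solution for all $t\ge0$. We only use $0\le t\le1$. With respect to the metric $(g_{i\bar j})$ of $\omega_t$, we write for real functions
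\[
\Delta f=g^{i\bar j}f_{i\bar j},\qquad \lan\D f,\D h\ran=\operatorname{Re}(g^{i\bar j}f_ih_{\bar j}),\qquad \Box=\p_t-\Delta .
\]
Put $H=H_t=\p_t\varphi_t$. Then $\Box H=0$ and $H_0=F-G$, so the maximum principle gives
\begin{equation}\label{speed}
|H_t|\le\eps,\qquad |\varphi_t-\varphi_s|\le\eps|t-s| .
\end{equation}
We also have
\begin{gather}
\p_t\omega_t=-\Ric(\omega_t)+\chi,\qquad \chi=\Ric(\omega_X)-\ddb G,\label{krf}\\
\Box\varphi_t=H-n+\tr_{\omega_t}\omega_X\ge\tr_{\omega_t}\omega_X-n-1.\label{boxphi}
\end{gather}

Let $\mu_1,\dots,\mu_n>0$ be the eigenvalues of $\omega_X$ with respect to $\omega_t$, and let $\sigma_k$ be their $k$-th elementary symmetric function. The next lemma is a parabolic Schwarz lemma for exterior powers; compare \cite{Lu,ST,N2}. Its point is that the derivatives of $G$ enter only in front of $\sigma_{k+1}$.

\begin{lem}\label{schwarz}
There is $B>0$, depending only on $(X,\omega_X)$, such that
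\begin{equation}\label{sch}
\Box(\log\sigma_k+G)\le B\sigma_1+C_\eps\,\sigma_{k+1}^{\frac1{k+1}},\qquad 1\le k\le n-1.
\end{equation}
Moreover, $\sigma_1\le e^{C_\eps/t}$ for $0<t\le1$.
\end{lem}

\begin{proof}
The identity map of $\Lambda^kTX$ is a holomorphic section $s$ of $\Lambda^kT^*X\otimes\Lambda^kTX$. Equip the first factor with the metric induced by $\omega_t$, and the second with the one induced by $\omega_X$. Then $|s|^2=\sigma_k$. If $\Theta$ is the Chern curvature of this bundle, then
\[
\ddb\log|s|^2\ge-\frac{\lan\sqrt{-1}\,\Theta s,s\ran}{|s|^2}.
\]
At a given point, choose an $\omega_t$-unitary frame which diagonalizes $\omega_X$, and put $p_i=\frac{\mu_i}{\sigma_k}\frac{\p\sigma_k}{\p\mu_i}\in[0,1]$. We take the trace with respect to $\omega_t$. The first factor contributes the Ricci curvature $R_{i\bar j}$ of $\omega_t$, and the curvature of the second factor is bounded by a fixed multiple of $\omega_X$. Hence
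\[
\Delta\log\sigma_k\ge\sum_ip_iR_{i\bar i}-B'\sigma_1,\qquad B'=B'(X,\omega_X).
\]
By \eqref{krf}, $\p_t\log\sigma_k=\sum_ip_i(R_{i\bar i}-\chi_{i\bar i})$. Since $\Ric(\omega_X)$ is bounded by a multiple of $\omega_X$, we get
\begin{equation}\label{sch0}
\Box\log\sigma_k\le B\sigma_1+\sum_ip_iG_{i\bar i}.
\end{equation}
Now $\Box G=-\sum_iG_{i\bar i}$ and $|G_{i\bar i}|\le C_\eps\mu_i$. By Maclaurin's inequality,
\[
\sum_i(1-p_i)\mu_i=(k+1)\frac{\sigma_{k+1}}{\sigma_k}\le C\sigma_{k+1}^{\frac1{k+1}} .
\]
This proves \eqref{sch}.

By \eqref{sch0}, $\Box\log\sigma_1\le A\sigma_1$ for some $0<A\le C_\eps$. By \eqref{boxphi}, the function $Q=t\log\sigma_1-(A+2)\varphi_t$ satisfies
\[
\Box Q\le\log\sigma_1-2\sigma_1+C_\eps\le C_\eps-\sigma_1 .
\]
At a maximum point of $Q$ on $X\times[0,1]$, either $t=0$ or $\sigma_1\le C_\eps$. Thus $Q\le C_\eps$, which gives the last assertion.
\end{proof}

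\begin{prop}\label{lower}
One can choose $\eps$, depending only on $X$, $\omega_X$, $m$, so that
\begin{equation}\label{tr}
\tr_{\omega_t}\omega_X\le Ct^{-\frac12},\qquad 0<t\le1.
\end{equation}
In particular, $C^{-1}\omega_X\le\omega_1\le C\omega_X$.
\end{prop}

\begin{proof}
There is $\Lambda>0$, independent of $\eps$, with $|G-B\varphi_t|\le\Lambda$ for $0\le t\le1$. We set
\[
\Lambda'=\Lambda+2n+2,\qquad C_0=\Lambda'e^{2\Lambda+5},\qquad\eps=C_0^{-2}.
\]
From now on we write $C$ for $C_\eps$. Let $M_k(t)=\sup_X\sigma_k^{1/k}(\cdot,t)$. We prove
\begin{equation}\label{Mk}
M_k(t)\le Ct^{-\frac12},\qquad0<t\le1,
\end{equation}
by downward induction on $k$. The case $k=n$ is clear, because $\sigma_n=e^{-H-G}$.

Assume \eqref{Mk} for $k+1$, and let $L=\frac1k(\log\sigma_k+G-B\varphi_t)$. By \eqref{boxphi} and \eqref{sch}, there is a function $b(t)=C\sqrt t$ with $\Box(L-b)\le0$ for $t>0$. Fix a uniform $T_*\in(0,1]$ with $b(T_*)\le1$. We claim that
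\begin{equation}\label{step}
M_k(s)\le C_0M_k(T)\qquad\text{if }\ 0<\eps T\le s\le T\le T_* .
\end{equation}

Put $y=\sigma_k^{1/k}/M_k(T)$. Recall that $\sigma_k$ is the squared Hilbert-Schmidt norm of the identity from $(\Lambda^kTX,\omega_t)$ to $(\Lambda^kTX,\omega_X)$. Factoring this map through $(\Lambda^kTX,\omega_T)$, we find $\sigma_k\le(\tr_{\omega_t}\omega_T)^kM_k(T)^k$. Therefore
\[
\Box(\varphi_t-\varphi_T)=H-n+\tr_{\omega_t}\omega_T\ge y-n-1 .
\]
On $X\times[0,s]$ we have $|\varphi_t-\varphi_T|\le\eps T\le s$ by \eqref{speed}. Consider there
\[
Q=t\big(L-b-\log M_k(T)\big)-2(\varphi_t-\varphi_T).
\]
Since $|L-\log M_k(T)-\log y|\le\Lambda$, we have for $t>0$
\[
\Box Q\le\log y+\Lambda-2(y-n-1)\le\Lambda'-y .
\]
At a maximum point of $Q$, either $t=0$ or $y\le\Lambda'$. In both cases $Q\le s(\log\Lambda'+\Lambda+2)$. On the other hand, $Q\ge s(\log y-\Lambda-3)$ at $t=s$. Hence $y(\cdot,s)\le C_0$, which is \eqref{step}.

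Since $C_0=\eps^{-1/2}$, iteration of \eqref{step} gives
\[
M_k(t)\le C_0(T_*/t)^{\frac12}M_k(T_*),\qquad 0<t\le T_* .
\]
For $T_*\le t\le1$, we have $M_k(t)\le M_1(t)\le C$ by Lemma \ref{schwarz}. This completes the induction, and the case $k=1$ is \eqref{tr}. The upper bound for $\omega_1$ follows because $\omega_1^n\le C\omega_X^n$.
\end{proof}

\section{Estimates for the heat equation}\label{sec-heat}

By Proposition \ref{lower}, $\pm\chi\le Ct^{-1/2}\omega_t$. The Ricci term in \eqref{krf} cancels the one in Bochner's formula. So there is a uniform $C_1$ such that every smooth real function $f(x,t)$ satisfies
\begin{equation}\label{boch}
\Box|\D f|^2\le2\lan\D\Box f,\D f\ran-|\D\D f|^2-|\D\bar\D f|^2+C_1t^{-\frac12}|\D f|^2 .
\end{equation}
For $f_0\in C^\infty(X)$, let $S_tf_0$ denote the solution of $\Box f=0$ with initial value $f_0$. The operators $S_t$ preserve constants and order.

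\begin{lem}\label{grad}
For $f_0\in C^\infty(X)$, $a\in\mathbb R$ and $0<t\le1$,
\begin{equation}\label{bern}
t|\D S_tf_0|^2\le C\,S_t\big((f_0-a)^2\big).
\end{equation}
Moreover,
\begin{equation}\label{gradH}
t|\D H_t|^2\le C\big(m(t^{\frac14})^2+t^{\frac12}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $f=S_tf_0$. Since $\Box(f-a)^2=-2|\D f|^2$, \eqref{boch} gives
\[
\Box\big(te^{-2C_1\sqrt t}|\D f|^2+(f-a)^2\big)\le0 .
\]
Now \eqref{bern} follows from the maximum principle.

Fix $x\in X$. By truncating a multiple of $d(x,\cdot)^2$, we find a smooth function $\rho$ with $\rho(x)=0$, $\rho\ge d(x,\cdot)^2$ and $\ddb\rho\le C\omega_X$. By \eqref{tr}, $\Box(\rho+C\sqrt t)\ge0$ for a large $C$. Hence $S_t\rho(x)\le C\sqrt t$. For $r>0$, we divide a minimizing geodesic into pieces of length at most $r$ and obtain
\[
|H_0-H_0(x)|\le\Big(1+\frac{d(x,\cdot)}r\Big)\big(m(r)+Cr\big).
\]
Thus \eqref{bern}, with $f_0=H_0$ and $a=H_0(x)$, yields
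\[
t|\D H_t|^2(x)\le C\big(1+r^{-2}\sqrt t\big)\big(m(r)^2+r^2\big).
\]
Taking $r=t^{1/4}$, we get \eqref{gradH}.
\end{proof}

From now on we assume \eqref{sd}. Put
\[
V=\tfrac14|\D H|^2,\qquad\gamma(t)=C_2\big(t^{-\frac12}+t^{-1}m(t^{\frac14})^2\big),
\]
where $C_2\ge C_1$ is a large uniform constant. By \eqref{gradH} and \eqref{sd},
\begin{equation}\label{gam}
0\le V\le\gamma,\qquad t\gamma(t)\le C,\qquad\int_0^1\gamma(t)\,dt\le C .
\end{equation}
This is the only place where \eqref{sd} is used. We shall integrate with respect to
\[
d\nu_t=e^{-\frac12H_t}\omega_t^n=e^{\frac12H_t+G}\omega_X^n ,
\]
which is uniformly comparable to $\omega_X^n$. The exponent $\frac12$ is chosen so that the second derivatives of $H$ drop out of the following identity.

\begin{lem}\label{weight}
For every smooth function $h(x,t)$,
\begin{equation}\label{ddt}
\frac d{dt}\int_Xh\,d\nu_t=\int_X(\Box h+Vh)\,d\nu_t .
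\end{equation}
\end{lem}

\begin{proof}
We have $\p_t(d\nu_t)=\frac12\p_tH\,d\nu_t=\frac12\Delta H\,d\nu_t$. On the other hand,
\[
\int_X\Delta h\,d\nu_t=\int_Xh\,\Delta(e^{-\frac12H})\,\omega_t^n=\int_Xh\big(V-\tfrac12\Delta H\big)\,d\nu_t .
\]
Combining the two formulas gives \eqref{ddt}.
\end{proof}

\section{Proof of the isoperimetric inequality}\label{sec-iso}

\subsection{A logarithmic Sobolev inequality}
To reach the Euclidean exponent in \eqref{iso}, we need an estimate for $\omega_t$ at the scale $\sqrt t$.

\begin{prop}\label{lsi}
Let $0<t\le1$, and let $f>0$ be smooth with $\int_Xf\,d\nu_t=1$. Then
\begin{equation}\label{logsob}
\int_Xf\log f\,d\nu_t\le t\int_X\frac{|\D f|^2}f\,d\nu_t-n\log t+C .
\end{equation}
\end{prop}

\begin{proof}
Starting from the given time, we evolve $f$ up to time $1$ by $\Box f=-Vf$. Then $f$ stays positive, and $\ell=\log f$ satisfies $\Box\ell=|\D\ell|^2-V$. Write $[h]=\int_Xhf\,d\nu_t$. By \eqref{ddt} and integration by parts, respectively,
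\begin{align}
[h]'&=\big[\Box h-2\lan\D\ell,\D h\ran\big],\label{id1}\\
\big[\lan\D h,\D\ell\ran\big]&=-\big[h\big(\Delta\ell+|\D\ell|^2-\tfrac12\lan\D H,\D\ell\ran\big)\big].\label{id2}
\end{align}
In particular, $[1]=1$ at all times. Set
\[
I=[|\D\ell|^2],\qquad J=\tfrac12\big[\lan\D H,\D\ell\ran\big],\qquad q=\Delta\ell+\frac nt,\qquad Z=[q^2]^{\frac12}.
\]
Taking $h=\ell$ and $h=H$ in \eqref{id1}, and $h=1$ in \eqref{id2}, we get
\begin{equation}\label{three}
[\ell]'=-I-[V],\qquad[H]'=-4J,\qquad I=\frac nt-[q]+J .
\end{equation}
Note that $\frac12|\lan\D H,\D\ell\ran|\le\frac12(\gamma+|\D\ell|^2)$. So the last identity and \eqref{gam} give
\begin{equation}\label{Ibound}
I\le\frac{2n}t+2Z+\gamma\le C\Big(Z+\frac1t\Big).
\end{equation}
Since $0\le V\le\gamma$ and $\Delta\ell\le q$, \eqref{id2} with $h=V$ gives
\[
-2\big[\lan\D V,\D\ell\ran\big]\le\gamma(2Z+3I+\gamma).
\]
Next we take $h=|\D\ell|^2$ in \eqref{id1}. By \eqref{boch}, \eqref{Ibound} and $|\D\bar\D\ell|^2\ge\frac1n(\Delta\ell)^2$,
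\begin{align}
I'&\le-\frac1n[(\Delta\ell)^2]-2\big[\lan\D V,\D\ell\ran\big]+\gamma I\nonumber\\
&\le-\frac{Z^2}n+\frac2t[q]-\frac n{t^2}+C\gamma\Big(Z+\frac1t\Big).\label{Iprime}
\end{align}

Consider
\[
\mathcal W=[\ell]-tI+n\log t-\tfrac12[H].
\]
By \eqref{three}, \eqref{Iprime} and \eqref{gam},
\begin{align*}
\mathcal W'&=-2I+2J-[V]-tI'+\frac nt=2[q]-\frac nt-[V]-tI'\\
&\ge\frac tnZ^2-C\gamma(tZ+1)\ge-Ct\gamma^2-C\gamma\ge-C\gamma .
\end{align*}
Hence $\mathcal W(t)\le\mathcal W(1)+C$. At time $1$ the metric and the measure are uniformly equivalent to those of $\omega_X$. So Jensen's inequality, and the Sobolev inequality of $(X,\omega_X)$ applied to $\sqrt f$, give at this time
\[
[\ell]\le n\log\|f\|_{L^{\frac n{n-1}}(\nu_1)}\le n\log\big(C(1+I)\big)\le I+C .
\]
Thus $\mathcal W(1)\le C$. As $|[H]|\le1$, \eqref{logsob} follows.
\end{proof}

\begin{cor}\label{fk}
There is a uniform $c_1>0$ such that, if $0<t\le1$ and $w$ is a Lipschitz function with $\nu_t(\{w\ne0\})\le c_1t^n$, then
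\[
\int_Xw^2\,d\nu_t\le t\int_X|\D w|^2\,d\nu_t .
\]
\end{cor}

\begin{proof}
We may assume $\int w^2d\nu_t=1$. By approximation, \eqref{logsob} applies to $f=w^2$. By Jensen's inequality,
\[
-\log(c_1t^n)\le\int_Xw^2\log w^2\,d\nu_t\le4t\int_X|\D w|^2\,d\nu_t-n\log t+C .
\]
It suffices to take $c_1=e^{-C-4}$.
\end{proof}

\subsection{Heat flow of a characteristic function}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $f_0:X\to[0,1]$ be smooth and let $f=f_t=S_tf_0$. Denote
\[
P=\int_X|\D f_0|_\omega\,\omega^n,\qquad v(t)=\int_Xf_t\,d\nu_t,\qquad Y(t)=\int_Xf_t(1-f_t)\,d\nu_t .
\]
By \eqref{ddt} and \eqref{gam}, there is a uniform $C_3$ with
\begin{equation}\label{mass}
v(0)\le v(t)\le C_3v(0),\qquad\int_X(1-f_t)\,d\nu_t\ge\int_X(1-f_0)\,d\nu_0 .
\end{equation}
We assume $v(0)>0$ and proceed in three steps.

\medskip
\emph{Step 1 (The gradient estimate).}
For $\delta>0$, let $u=(|\D f|^2+\delta)^{1/2}$. Since
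\[
\big|\D|\D f|^2\big|^2\le2\big(|\D\D f|^2+|\D\bar\D f|^2\big)|\D f|^2,
\]
we obtain from \eqref{boch}
\[
\Box u=\frac{\Box|\D f|^2}{2u}+\frac{|\D|\D f|^2|^2}{4u^3}\le\gamma u .
\]
By \eqref{ddt}, $\frac d{dt}\int u\,d\nu_t\le2\gamma\int u\,d\nu_t$. Integrating and letting $\delta\to0$, we get $\int|\D f_t|\,d\nu_t\le CP$. Also $|\D f_t|\le Ct^{-1/2}$ by \eqref{bern}. Hence
\begin{equation}\label{energy}
\int_X|\D f_t|^2\,d\nu_t\le Ct^{-\frac12}P .
\end{equation}
As $\Box(f(1-f))=2|\D f|^2$, we have $Y'\le Ct^{-1/2}P+\gamma Y$. Therefore
\begin{equation}\label{Y}
Y(t)\le C\big(Y(0)+\sqrt t\,P\big).
\end{equation}

\medskip
\emph{Step 2 (Small volumes).}
Suppose $v(0)\le c_1/(4C_3)$, and define $t\le1$ by $c_1t^n=4C_3v(0)$. Then $\nu_t(\{f_t>\frac14\})\le4v(t)\le c_1t^n$. We use $f^2\le\frac12f+(f-\frac14)_+^2$ and apply Corollary \ref{fk} to $(f_t-\frac14)_+$. This gives
\[
v(t)=Y(t)+\int_Xf_t^2\,d\nu_t\le Y(t)+\frac12v(t)+t\int_X|\D f_t|^2\,d\nu_t .
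\]
By \eqref{mass}--\eqref{Y},
\begin{equation}\label{small}
v(0)\le C\big(Y(0)+v(0)^{\frac1{2n}}P\big).
\end{equation}

\medskip
\emph{Step 3 (Large volumes).}
Let $a=v(1)/\nu_1(X)$. By Proposition \ref{lower}, the Poincar\'e inequality holds at time $1$ with a uniform constant. So \eqref{energy} and \eqref{Y} give
\[
\nu_1(X)\,a(1-a)=Y(1)+\int_X(f_1-a)^2\,d\nu_1\le C\big(Y(0)+P\big).
\]
If $v(0)>c_1/(4C_3)$, we conclude from \eqref{mass} that
\begin{equation}\label{large}
\int_X(1-f_0)\,d\nu_0\le C\big(Y(0)+P\big).
\end{equation}

Finally, let $f_0$ run through smooth approximations of the characteristic function of $E$. Then $Y(0)\to0$, $v(0)\to\nu_0(E)$, and we can arrange that $P$ tends to a dimensional multiple of $\Area_\omega(\p E)$. One of \eqref{small}, \eqref{large} holds along a subsequence. Since $\nu_0$ is comparable to $\Vol_\omega$ and the total volume is fixed, either of them yields \eqref{iso}.
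\end{proof}

\section{Sharpness of the square Dini condition}\label{sec-ex}

In this section $m$ is as in Theorem \ref{main2}. We first work in $\mathbb C^n$, and write $x=\operatorname{Re}z_1$, $y=\operatorname{Re}z_2$. For a positive Hermitian matrix $g$, let $g'$ be obtained by deleting the second row and column. The area element induced by $g$ on the hyperplane $\{y=0\}$ is the Euclidean one multiplied by
\begin{equation}\label{area}
(\det g\cdot\det g')^{\frac12}.
\end{equation}
Indeed, the complex tangent space contributes $\det g'$, and the remaining real direction contributes $(\det g/\det g')^{1/2}$. We shall make $\det g'$ a Riesz product on this hyperplane, while keeping $\det g$ close to $1$ everywhere.

\begin{lem}\label{model}
Let $W\subset\mathbb C^n$ be a bounded open set, let $K\subset W\cap\{y=0\}$ be compact, and let $\eta>0$. There is $\phi\in C_0^\infty(W)$ such that $g=(\delta_{ij}+\phi_{i\bar j})$ is positive definite, $\Area_g(K)\le\eta$, and $\Phi=\log\det g$ satisfies
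\begin{equation}\label{modul}
|\Phi|\le\eta,\qquad|\Phi(z)-\Phi(z')|\le\eta\,m(|z-z'|),\qquad z,z'\in\mathbb C^n .
\end{equation}
\end{lem}

\begin{proof}
Here the constants $C$ depend only on $n$, $K$ and $W$.

\medskip
\emph{Step 1 (The Riesz product).}
For $k\ge1$, put
\[
\lam_k=8^k,\qquad r_k=16^{-k},\qquad a_k=\alpha\,m(r_k),
\]
where $\alpha>0$ is small and in particular $a_1\le\frac14$. The assumptions on $m$ give $a_{k+1}\le a_k\le4a_{k+1}$ and $\sum a_k^2=\infty$. Let
\[
R_0=1,\qquad R_k(x)=\prod_{j=1}^k(1+a_j\cos\lam_jx).
\]
Then $2^{-k}\le R_k\le2^k$. Since $\sum_{j\le k}a_j\lam_j^l\le2a_k\lam_k^l$ for $l\ge1$, we have
\begin{equation}\label{Rder}
|(\log R_{k-1})^{(l)}|\le Ca_k\lam_k^l,\qquad1\le l\le3 .
\end{equation}
Moreover, for $s\in\mathbb R$,
\begin{equation}\label{Rdoub}
\Big|\log\frac{R_{k-1}(x-s/\lam_k)}{R_{k-1}(x)}\Big|\le C\sum_{j<k}\min\{1,8^{j-k}|s|\}\le C\log(2+|s|).
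\end{equation}
The frequencies of the trigonometric polynomial $R_k-R_{k-1}=a_kR_{k-1}\cos\lam_kx$ have absolute value in $[\frac12\lam_k,\frac32\lam_k]$. Fix a real even Schwartz function $\Gamma$ with $\int\Gamma(s)e^{-\sqrt{-1}s\xi}ds=-\xi^{-2}$ for $\frac12\le|\xi|\le\frac32$, and set
\[
\psi_k(x)=\lam_k^{-2}\int_{\mathbb R}\Gamma(s)\,(R_k-R_{k-1})(x-s/\lam_k)\,ds .
\]
Then $\psi_k''=R_k-R_{k-1}$. Letting the derivatives fall on $\Gamma$ and using \eqref{Rdoub}, we obtain
\begin{equation}\label{psider}
|\psi_k^{(l)}(x)|\le Ca_k\lam_k^{l-2}R_{k-1}(x),\qquad0\le l\le3 .
\end{equation}

\medskip
\emph{Step 2 (The potential).}
Let $d_0=\operatorname{dist}(K,\p W)$. Choose smooth functions $0\le\tau_k\le1$, equal to $1$ where $\operatorname{dist}(\cdot,K)\le2^{-k-1}d_0$ and supported where $\operatorname{dist}(\cdot,K)<2^{-k}d_0$, with $|D^l\tau_k|\le C2^{kl}$ for $l\le3$. Fix $\theta\in C_0^\infty((-2,2))$ with $\theta=1$ on $[-1,1]$. Define
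\[
\zeta_k=\tau_k\,\theta\Big(\frac{\lam_ky}{R_{k-1}(x)}\Big),\qquad v_k=\psi_k(x)+\frac{y^2}2\Big(\frac1{R_k(x)}-\frac1{R_{k-1}(x)}\Big),
\]
and, for a large integer $N$,
\[
\phi=4\sum_{k=1}^N\zeta_kv_k\in C_0^\infty(W).
\]
Let $Z_k=\operatorname{supp}\zeta_k$ for $k\le N$, and $Z_k=\emptyset$ for $k>N$. Since $2R_k/\lam_{k+1}<R_{k-1}/\lam_k$, we have $\zeta_k=1$ near $Z_{k+1}\cup K$. We claim that, for small $\alpha$, the matrix $g$ is positive definite and
\begin{equation}\label{layer}
|\Phi|\le Ca_k,\qquad|D\Phi|\le\frac{Ca_k}{r_k}\qquad\text{on }Z_k\setminus Z_{k+1}.
\end{equation}

Let $p\in Z_k\setminus Z_{k+1}$. Near $p$ we have $\phi=4\sum_{j<k}v_j+4\zeta_kv_k$, and the sum telescopes. Thus $g=\hat g+4\big((\zeta_kv_k)_{i\bar j}\big)$, where
\begin{equation}\label{ghat}
\hat g=\begin{pmatrix}R_{k-1}+\frac12y^2(1/R_{k-1})''&y(1/R_{k-1})'\\[2pt] y(1/R_{k-1})'&1/R_{k-1}\end{pmatrix}\oplus I_{n-2}.
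\end{equation}
Let $R$ be the value of $R_{k-1}$ at $p$, so that $|y(p)|\le2R/\lam_k$. We introduce coordinates $w$ by
\[
z=p+\lam_k^{-1}\big(w_1,\,Rw_2,\,R^{\frac12}w_3,\dots,R^{\frac12}w_n\big),
\]
and multiply all potentials by $\lam_k^2/R$. This replaces $g$ by $TgT$, where $T=\operatorname{diag}(R^{-1/2},R^{1/2},1,\dots,1)$, and does not change the determinant. At $w=0$, the following bounds hold for derivatives with respect to $w$.
\begin{itemize}
\item[(i)] By \eqref{Rder} and \eqref{ghat}, $T\hat gT-I_n$ and its first derivatives are bounded by $Ca_k$.
\item[(ii)] By \eqref{Rder} and \eqref{psider}, $\lam_k^2R^{-1}v_k$ and its derivatives up to order three are bounded by $Ca_k$.
\item[(iii)] By \eqref{Rder} and $2^k\max\{1,R\}\le\lam_k$, $\zeta_k$ and its derivatives up to order three are bounded by $C$.
\end{itemize}
Hence $TgT-I_n$ and its first derivatives are bounded by $Ca_k$ at $w=0$. Returning to the coordinates $z$ multiplies first derivatives by at most $2^k\lam_k=r_k^{-1}$. This proves the claim. Outside $Z_1$ we have $g=I_n$ and $\Phi=0$.

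\medskip
\emph{Step 3 (The modulus of continuity).}
Let $r=|z-z'|>0$, and let $k\ge1$ be the first index with $r_k\le r$. By \eqref{layer}, $|\Phi|\le Ca_k\le C\alpha\,m(r)$ on $Z_k$. Since $m(s)/s$ is nonincreasing, \eqref{layer} also gives $|D\Phi|\le C\alpha\,m(r)/r$ outside $Z_k$. If the segment from $z$ to $z'$ misses $Z_k$, we integrate along it. Otherwise we integrate from each endpoint to the nearest point of the segment in $Z_k$. In both cases
\[
|\Phi(z)-\Phi(z')|\le C\alpha\,m(r).
\]
Also $|\Phi|\le Ca_1$ everywhere. So we can fix $\alpha$, independently of $N$, such that \eqref{modul} holds.

\medskip
\emph{Step 4 (The area).}
On $K$ we have
\begin{equation}\label{onK}
g=\operatorname{diag}(R_N,R_N^{-1},1,\dots,1),
\end{equation}
so the factor \eqref{area} equals $R_N(x)^{1/2}$. The following estimate is classical \cite{Z}. For $0\le a\le\frac14$,
\[
(1+a\cos s)^{\frac12}\le1+\frac a2\cos s-\frac{a^2}{16}\cos^2s .
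\]
The right-hand side is a trigonometric polynomial of degree at most two with mean $1-a^2/32$. A sum $\sum l_j\lam_j$ with integers $|l_j|\le2$ vanishes only if all $l_j$ vanish. Therefore
\[
\frac1{2\pi}\int_0^{2\pi}R_N^{\frac12}\,dx\le\prod_{k=1}^N\Big(1-\frac{a_k^2}{32}\Big)\longrightarrow0\qquad\text{as }N\to\infty .
\]
Since $K$ is bounded, $\Area_g(K)\le\eta$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
In suitable coordinates near a point of $X$, we have $\omega_X=\ddb(|z|^2+O(|z|^4))$. We cut off the term $O(|z|^4)$ at a small scale $s$. This gives a K\"ahler metric $\hat\omega\in[\omega_X]$ which equals $\ddb|z|^2$ on $\{|z|<s\}$, and for which $\hat F=\log(\hat\omega^n/\omega_X^n)$ has Lipschitz constant $O(s)$. Since $m(r)\ge cr$ for $r\le\operatorname{diam}X$, we can fix $s$ so that $\hat\omega\in\cK(m/2)$.

Fix an open cube $Q\Subset\{|z|<s\}$ with sides parallel to the real coordinate axes, and let $A_1,\dots,A_{4n}$ be its open faces. Given $\delta>0$, choose compact sets $K_i\subset A_i$ such that $A_i\setminus K_i$ has Euclidean area at most $\delta$. Choose pairwise disjoint neighborhoods $W_i\Subset\{|z|<s\}$ of the $K_i$, so small that $W_i$ meets $\p Q$ and the hyperplane containing $A_i$ only inside $A_i$.

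After a unitary change of coordinates and a translation, each of these hyperplanes is $\{y=0\}$. Let $\phi_i$ and $\Phi_i$ be given by Lemma \ref{model} for $K_i$, $W_i$ and a small $\eta\le\min\{1,\delta\}$, and set
\[
\omega=\hat\omega+\ddb\sum_i\phi_i .
\]
This is a K\"ahler metric in $[\omega_X]$ with $F=\hat F+\sum_i\Phi_i$. The distance $d$ is comparable to the Euclidean one in the chart, and $m(Lr)\le\sqrt L\,m(r)$ for $L\ge1$. Hence \eqref{modul} shows that $\omega\in\cK(m)$ if $\eta$ is small enough.

It remains to bound the area of $A_i\setminus K_i$. On each complex hyperplane contained in the real hyperplane of $A_i$, the function $\phi_i$ has compact support in $A_i$. By Stokes' theorem on these slices, $\int_{A_i}\det g'$ equals the Euclidean area of $A_i$. By \eqref{area}, the bound $\det g\le e$ and the Cauchy-Schwarz inequality,
\[
\Area_\omega(A_i\setminus K_i)\le C\sqrt\delta ,
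\]
where $C$ depends only on $Q$. Thus $\Area_\omega(\p Q)\le C(\delta+\sqrt\delta)$. Since $F$ is bounded, the volumes of $Q$ and $X\setminus Q$ are bounded below independently of $\delta$. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{rem}\label{unbdd}
The failure of \eqref{sd} was used only to make the area small. For any nonzero modulus with $m(r)/\sqrt r$ nonincreasing, the same construction gives metrics in $\cK(m)$ which satisfy \eqref{onK}, with $0\in K$ and $N$ arbitrary. If $\int_0^1m(r)r^{-1}dr=\infty$, then $R_N(0)=\prod_{k\le N}(1+a_k)\to\infty$. So when such an $m$ is square Dini but not Dini, the metrics in $\cK(m)$ are not uniformly equivalent to $\omega_X$, although they satisfy \eqref{iso} uniformly.
\end{rem}

\end{document}
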